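\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\def\eps{\epsilon}
\def\nat{\natural}
\def\p{\partial}
\def\F{{\mathbb F}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\CP{{\mathbb C}{\mathbb P}}
\def\CH{{\mathcal H}}
\def\bth{\bar\theta}
\def\id{{\mathit id}}
\def\pt{{\mathit pt}}
\def\HF{\operatorname{HF}}
\def\CF{\operatorname{CF}}
\def\HH{\operatorname{H}}
\def\dist{\operatorname{dist}}
\def\Int{\operatorname{int}}
\def\Fix{\operatorname{Fix}}
\def\s{\operatorname{c}}
\def\chom{\operatorname{c_{\scriptscriptstyle hom}}}

\begin{document}

\title[Isolated Invariant Sets of Pseudo-Rotations]{Isolated Invariant Sets of Hamiltonian Pseudo-Rotations}
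\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ginzburg and G\"urel proved that the fixed points of a Hamiltonian pseudo-rotation of $\CP^n$ are not isolated as invariant sets. We treat arbitrary closed invariant sets. For a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points, every proper isolated invariant set has zero cohomological Conley index and zero homological capacity. Each fixed point of a pseudo-rotation is joined by an invariant continuum to the boundary of any proper compact neighborhood, and the resulting lower bound on the dimension of invariant sets is sharp. Finally, we show that in finite smoothness isolated invariant sets do occur: for $n\geq 3$ there is a pseudo-rotation, generated by a $C^{n-1}$ Hamiltonian, with an isolated invariant circle.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

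This paper concerns closed invariant sets of Hamiltonian diffeomorphisms of $\CP^n$ with finitely many periodic points. The basic examples of such maps are the \emph{pseudo-rotations}, which have exactly $n+1$ periodic points. We ask which invariant sets of these maps can be isolated.

We show that a proper isolated invariant set is detected neither by the cohomological Conley index nor by symplectic capacity. We also show, by an example of finite smoothness, that it nevertheless need not be empty. The main tool is a topological property of the space of periodic pseudo-orbits: one of its components maps onto $\CP^n$ with non-zero degree.

\subsection{Pseudo-rotations and the Le Calvez--Yoccoz theorem}
A compact set $K=\varphi(K)$ is \emph{isolated}, or locally maximal, if it has a compact neighborhood containing no complete orbits other than those in $K$. Such a neighborhood is called isolating.

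Le Calvez and Yoccoz, \cite{LY}, proved that a homeomorphism of $S^2$ is never minimal on the complement of a finite invariant set. Franks, \cite{Fr}, showed that the set of periodic points, if finite, is not isolated. The first result of this kind in higher dimensions is due to Ginzburg and G\"urel, \cite[Thm.\ 1.2]{GG}: a fixed point of a pseudo-rotation of $\CP^n$ is never an isolated invariant set. More generally, call a fixed point $x$ \emph{essential} if the local Floer homology $\HF(x^k)$ is non-zero for all $k\in\N$. All fixed points of a pseudo-rotation are essential, and an essential fixed point is not an isolated invariant set when the number of periodic points is finite; see \cite[Sect.\ 4]{GG} and also \cite{Al}.

Two further classes of proper invariant sets of pseudo-rotations are known not to be isolated. Cristofaro-Gardiner and Prasad, \cite[Sect.\ 2]{CP}, observe that their method applies to sets containing all the fixed points. \c{C}ineli, Seyfaddini and Tanny, \cite[Cor.\ 2]{CST}, treat heavy sets containing no fixed points.

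\subsection{Main results}
Maps and Hamiltonians are $C^\infty$ unless stated otherwise. The Conley index and the homological capacity $\chom$ are recalled in Section \ref{sec:prelim}.

\begin{Theorem}
\label{thm:main}
Let $\varphi$ be a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points, and let $K\neq\CP^n$ be an isolated invariant set. Then
\begin{itemize}
\item[(i)] the cohomological Conley index of $K$ is zero over every field;
\item[(ii)] $\chom(K)=0$;
\item[(iii)] $K$ contains no essential fixed point.
\end{itemize}
Assertions (i) and (ii) hold whenever $\varphi$ is generated by a $C^2$ Hamiltonian.
\end{Theorem}

Assertion (iii) contains the statements from \cite{GG} and \cite{CP} just quoted, and (ii) extends that of \cite{CST} from heavy sets to all sets of positive capacity. Assertion (i) appears to have no earlier counterpart for sets without periodic points.

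\begin{Corollary}
\label{cor:main}
A proper isolated invariant set of a pseudo-rotation of $\CP^n$ is nowhere dense, has connected complement, and contains no periodic points and no Lagrangian tori. A pseudo-rotation has no closed normally hyperbolic invariant submanifold of positive codimension.
\end{Corollary}

We derive (iii) from the following analog of the invariant continua (hedgehogs) of P\'erez-Marco, \cite{PM}. The neighborhood $X$ need not be small and $x$ may be degenerate.

\begin{Theorem}
\label{thm:continua}
Let $x$ be an essential fixed point of a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points. Every compact neighborhood $X\neq\CP^n$ of $x$ contains a compact connected invariant set which contains $x$ and meets $\p X$. Consequently, the points with non-dense orbits form a set of Hausdorff dimension at least one in every non-empty open subset of $\CP^n$.
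\end{Theorem}

One might expect the last bound to grow with $n$. It does not.

\begin{Theorem}
\label{thm:dim-one}
For every $n\geq 1$, there is a pseudo-rotation of $\CP^n$ for which the points with non-dense forward orbits form a set of Hausdorff dimension one. In particular, all its proper closed invariant sets have dimension at most one.
\end{Theorem}

The cleanest possible form of Theorem \ref{thm:main} would say that $K=\emptyset$. In the regularity class where we prove (i) and (ii), this is false.

\begin{Theorem}
\label{thm:example}
Let $2\leq d\leq n$. There exist an embedded torus $K\subset\CP^n$ of dimension $n-d$ and an autonomous $C^d$ Hamiltonian $H$, smooth outside $K$, such that $K$ is an isolated invariant set of $\varphi_H$, the map $\varphi_H|_K$ is a minimal translation, and $\varphi_H$ has exactly $n+1$ periodic points outside $K$.
\end{Theorem}

For $d=n-1$ we obtain a pseudo-rotation with an isolated invariant circle. For $d=n$ we obtain a map with finitely many periodic points and a fixed point which is isolated as an invariant set. We do not know whether a $C^\infty$ pseudo-rotation can have a non-empty proper isolated invariant set; see Remark \ref{rmk:smooth}.

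Sections \ref{sec:prelim} and \ref{sec:background} collect the known facts we use. In Section \ref{sec:sets} we state the result on pseudo-orbits and derive its consequences. The examples are constructed in Section \ref{sec:examples}, and the Floer theoretic arguments are given in Section \ref{sec:energy}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and notation}
We use the conventions of \cite[Sect.\ 2]{GG}. Throughout, $M=\CP^n$ and $\lambda$ is the area of a line. All homology groups have coefficients in an arbitrary fixed field $\F$, and $\mu$ generates $\HH^{2n}(M)$. A one-periodic Hamiltonian $H$ viewed as $k$-periodic is denoted by $H^{\nat k}$, and $\nat$ also denotes concatenation. Outside Section \ref{sec:examples} we assume, after a change of time, that $H_t=0$ for $t$ near $\Z$.

Floer complexes are formed only for smooth non-degenerate Hamiltonians $F$, with a generic time-dependent almost complex structure close to the standard one. The complex generated by the capped orbits with action in an interval $I$ is $\CF^I(F)$, and its homology is $\HF^I(F)$. The action of a chain is the largest action of an orbit entering it. The energy $E(u)=\int|\p_su|^2$ of a Floer cylinder is the difference of the actions of its ends.

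\subsection{Cap product and spectral invariants}
For a generic cycle $\zeta$ in $M$, counting Floer cylinders with $u(0,0)\in\zeta$ defines a chain map $\Phi_\zeta$ which does not increase the action. On $\HF^I(F)$ we have
\begin{equation}
\label{eq:cap}
\big(\Phi_{[\CP^{n-1}]}\big)^n=\Phi_{[\pt]};
\end{equation}
see \cite{LO} and \cite[Sect.\ 2.3]{GG}. The total Floer homology has one generator $\alpha_l$ in each degree $2l-n$, $l\in\Z$, and $\Phi_{[\pt]}\alpha_{l+n}=\alpha_l$.

The spectral invariant $\s_l(F)$ is the least action of a cycle representing $\alpha_l$. It extends by continuity to $C^2$ Hamiltonians, takes values in the action spectrum, and satisfies
\begin{equation}
\label{eq:spec}
\s_l\leq\s_{l+1},\qquad \s_{l+n+1}=\s_l+\lambda.
\end{equation}
The $\gamma$-norm of a Hamiltonian diffeomorphism is the infimum of $\s_n-\s_0$ over the Hamiltonians generating it. Changing the generating Hamiltonian shifts the index $l$ and adds a constant to all $\s_l$, and loops of rotations realize every shift; see \cite{Se}. Hence
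\begin{equation}
\label{eq:gamma}
\gamma(\varphi_F)=\min_l\big(\s_{l+n}(F)-\s_l(F)\big).
\end{equation}
We will need the theorem of Kislev and Shelukhin, \cite{KS}, that $\gamma$ bounds the boundary depth. It says that in the total Floer complex
\begin{equation}
\label{eq:depth}
\text{a boundary of action $a$ has a primitive of action at most $a+\gamma(\varphi_F)$.}
\end{equation}

For an open set $U$, the \emph{homological capacity} $\chom(U)$ is the supremum of $\gamma(\varphi_G)$ over Hamiltonians $G$ supported in $U$. For a closed set $K$, put $\chom(K)=\inf_{U\supset K}\chom(U)$. Balls and Lagrangian tori have positive capacity; see \cite[Sect.\ 5.1.2]{GG}.

\subsection{Pseudo-orbits and the Conley index}
\label{sec:conley}
A \emph{$\delta$-pseudo-orbit} is a sequence $z_j$ with $\dist(\varphi(z_j),z_{j+1})<\delta$ for all $j$.

\begin{Lemma}
\label{lemma:chains}
Let $N$ be an isolating neighborhood of $K$ and let $V\supset K$ be open. For small $\delta$, every bi-infinite $\delta$-pseudo-orbit contained in $N$ is contained in $V$.
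\end{Lemma}

\begin{proof}
Otherwise, a diagonal limit as $\delta\to0$ is a complete orbit in $N$ through a point outside $V$.
\end{proof}

We follow Franks and Richeson, \cite[Sect.\ 3 and 4]{FR}. Every neighborhood of an isolated invariant set $K$ contains a \emph{filtration pair}. This is a compact polyhedral pair $(N,L)$ such that, with $W=N\setminus L$, the closure $\bar W$ is an isolating neighborhood of $K$ and
\begin{equation}
\label{eq:pair}
\varphi(\bar W)\subset\Int N,\qquad \varphi(L)\cap\bar W=\emptyset.
\end{equation}
Then $\varphi$ induces a continuous pointed map $f\colon N/L\to N/L$. The cohomological Conley index of $K$ is \emph{zero} if $f^*$ is nilpotent on $\HH^*(N,L)$. This condition does not depend on the pair.

\section{Background results on pseudo-rotations}
\label{sec:background}

In this section, and in Sections \ref{sec:sets} and \ref{sec:energy}, $H$ is a $C^2$ Hamiltonian on $M$ and $\varphi=\varphi_H$ has finitely many periodic points. The first fact we need is the $\gamma$-norm convergence from \cite[Cor.\ 5.2]{GG}. Its validity for any finite number of periodic points is noted in \cite{JS}.

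\begin{Lemma}
\label{lemma:dirichlet}
For every $\eta\in(0,\lambda/4)$ there is $k\in\N$ such that the action spectrum of $H^{\nat k}$ lies in $\lambda\Z+(-\eta,\eta)$. For such $k$, there are $n+1$ consecutive spectral invariants of $H^{\nat k}$ in $(-\eta,\eta)$, and $\gamma(\varphi^k)<2\eta$.
\end{Lemma}

\begin{proof}
Let $k_0$ be a common period of the periodic points, and let $a_i\in\R/\lambda\Z$ be their actions for $H^{\nat k_0}$. The actions for $H^{\nat k_0k_1}$ are $k_1a_i$, so Dirichlet's theorem provides $k=k_0k_1$. The rest follows from \eqref{eq:spec} and \eqref{eq:gamma}.
\end{proof}

The second fact is Shelukhin's theorem on the Hofer--Zehnder conjecture, applied to the iterates of $\varphi$.

\begin{Theorem}[\cite{Sh}]
\label{thm:HZ}
If $H$ is smooth, then $\sum_{y\in\Fix\varphi^k}\dim\HF(y)\leq n+1$ for every $k\in\N$, where $\HF(y)$ is the local Floer homology of $\varphi^k$ at $y$.
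\end{Theorem}

\section{Invariant sets}
\label{sec:sets}

Let $Z_k(\delta)\subset M^{\Z/k\Z}$ be the open set of $k$-periodic $\delta$-pseudo-orbits, and let $e_j(z)=z_j$ be the coordinate projections. The following result is proved in Section~\ref{sec:energy}.

\begin{Theorem}
\label{thm:sweep}
For every $\delta>0$ there exist $k\in\N$ and a connected component $Z$ of $Z_k(\delta)$ such that $e_0^*\mu\neq0$ in $\HH^{2n}(Z)$. When $H$ is smooth, $Z$ can be chosen to contain the constant sequence at every essential fixed point.
\end{Theorem}

In particular $e_0(Z)=M$, since $\mu$ vanishes on the complement of a point.

\subsection{Vanishing of the Conley index}
The idea is to compare $\varphi$ with the cyclic shift of coordinates on $Z$. The preimage of an isolating neighborhood contains no complete orbit of the shift, so the index ``upstairs'' is zero. A map of non-zero degree loses no cohomology, so the index of $K$ is zero too.

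\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Choose a filtration pair $(N,L)$ with $N\neq M$, and an open set $V$ with $K\subset V\subset\bar W$. Take $\delta$ smaller than the injectivity radius and such that Lemma \ref{lemma:chains} holds for $\bar W$ and $V$. By \eqref{eq:pair}, we may also require that the $\delta$-neighborhood of $\varphi(\bar W)$ lie in $N$ and that the $\delta$-neighborhood of $\varphi(L)$ miss $W$.

By Theorem \ref{thm:sweep}, there are a compact connected polyhedron $Y\subset Z_k(\delta)$ and a class $\xi\in\HH_{2n}(Y)$ with $(e_0)_*\xi=[M]$. From now on we restrict all $e_j$ to $Y$.

\emph{Step 1: no $z\in Y$ has all its coordinates in $\bar W$.} The set of such $z$ is closed. It is also open, since by Lemma \ref{lemma:chains} it equals the set of $z$ with all coordinates in $V$. It is not all of $Y$, because $e_0$ is onto. Hence it is empty.

\emph{Step 2: lifting the index map.} Set $Q_j=e_j^{-1}(N)/e_j^{-1}(L)$, and let $\bar e_j\colon Q_j\to N/L$ be the induced map. Define $t_j\colon Q_j\to Q_{j+1}$ by $t_j(z)=z$ if $z_j$ and $z_{j+1}$ are both in $W$, and send all other points to the base point.

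On the closed set $e_j^{-1}(\bar W)$, this is the inclusion into $e_{j+1}^{-1}(N)$ followed by the quotient map. On the closed set $e_j^{-1}(L)$ it is constant. Thus $t_j$ is continuous. The short geodesic from $\varphi(z_j)$ to $z_{j+1}$ lies in $N$ when $z_j\in\bar W$, and misses $W$ when $z_j\in L$. These geodesics therefore give a pointed homotopy $f\circ\bar e_j\simeq\bar e_{j+1}\circ t_j$. Consequently,
$$
f^k\circ\bar e_0\simeq\bar e_0\circ t_{k-1}\circ\dots\circ t_0 .
$$
The right-hand side is constant by Step 1, so $\bar e_0^*\circ(f^*)^k=0$.

\emph{Step 3: $\bar e_0^*$ is injective in \v{C}ech cohomology.} Let $a\in\HH^i(N,L)$. The cap product $e_0^*a\frown\xi$ lies in $\HH_{2n-i}\big(Y\setminus e_0^{-1}(L),\,Y\setminus e_0^{-1}(N)\big)$. By naturality,
$$
(e_0)_*(e_0^*a\frown\xi)=a\frown[M]\in\HH_{2n-i}(M\setminus L,\,M\setminus N).
$$
The map $a\mapsto a\frown[M]$ is the Poincar\'e--Lefschetz isomorphism, \cite[Sect.\ VIII.7]{Do}. Hence $e_0^*a=0$ implies $a=0$.

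By Steps 2 and 3, $(f^*)^k=0$.
\end{proof}

\subsection{Invariant continua}

\begin{proof}[Proof of Theorems \ref{thm:continua} and \ref{thm:main}(iii)]
Fix $\delta>0$ and take $Z$ from Theorem \ref{thm:sweep}. There is a path $z(s)$ in $Z$ from the constant sequence at $x$ to a sequence with $z_0\notin X$. Stop it when some coordinate first reaches $\p X$, and let $Y_\delta\subset X$ be the union of the $k$ paths $z_j(s)$.

The set $Y_\delta$ is compact and connected, contains $x$ and meets $\p X$. The Hausdorff distance from $Y_\delta$ to $\varphi(Y_\delta)$ is at most $\delta$. A Hausdorff limit of the sets $Y_\delta$ along a sequence $\delta\to0$ is the required invariant continuum.

Given a non-empty open set $U$, apply this to the complement $X$ of a small open ball with closure in $U\setminus\{x\}$. We get a continuum of non-dense orbits which meets $U$ and is not a point. Its intersection with $U$ has positive one-dimensional Hausdorff measure.

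Finally, suppose that an isolated invariant set $K\neq M$ contains $x$, and take an isolating neighborhood $X\neq M$ of $K$. The continuum then lies in $K$ and meets $\p X$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}(ii), proved in Section \ref{sec:capacity}, the set $K$ contains no balls and no Lagrangian tori. By (iii), it contains no periodic points.

Let $U$ be the component of $M\setminus K$ containing some fixed point. Then $K\cup U$ is closed and invariant. It is isolated by $N\cup U$ whenever $N$ isolates $K$. By (iii), $K\cup U=M$.

A closed normally hyperbolic submanifold is isolated. For a suitable filtration pair, $N/L$ is homotopy equivalent to the Thom space of the unstable bundle and $f^*$ preserves the $\Z/2\Z$ Thom class. In positive codimension this contradicts (i).
\end{proof}

\section{Examples}
\label{sec:examples}

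\subsection{Invariant sets of dimension one}
We use the conjugation method of Anosov and Katok, \cite{AK}, in the symplectic form of Le Roux and Seyfaddini, \cite{LS}. The device of moving many small balls goes back to Katok, \cite{Ka}. Holomorphic hedgehogs of dimension one were constructed by Biswas, \cite{Bi}.

Let $S_t$, $t\in\R/\Z$, be the circle action on $M$ with weights $0,1,\dots,n$, and let $\Fix S$ be its fixed point set. For a prime $q>n$, the group $\Z_q$ generated by $S_{1/q}$ acts freely off $\Fix S$. Write $\CH^s(X)$ for the Hausdorff content, i.e., the infimum of $\sum(\operatorname{diam}U_i)^s$ over countable covers of $X$.

\begin{Lemma}
\label{lemma:AK}
Let $q>n$ be prime, $W\neq\emptyset$ open, $s>1$ and $\eps>0$. There exist an $S$-invariant open set $B\supset\Fix S$ and a Hamiltonian diffeomorphism $g$, commuting with $\Z_q$ and equal to $\id$ near $\Fix S$, such that $g(W)$ meets every $S$-orbit outside $B$ and $\CH^s(g^{-1}(B))<\eps$.
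\end{Lemma}

\begin{proof}
We may replace $W$ by $\Z_qW$. Let $B$ and $B'$ be the $\varrho$- and $2\varrho$-neighborhoods of $\Fix S$, with $\varrho$ so small that $\CH^s(B')<\eps/2$.

Choose Darboux charts $Q_i=(-\tau_i,\tau_i)\times D_i$, $i=1,\dots,l$, with $D_i\subset\R^{2n-1}$ a ball, in which $S$ translates the first coordinate $t$. We take each $Q_i$ so small that the chart extends past $\bar Q_i$ and that $\bar Q_i$ misses $\Fix S$ and its own non-trivial $\Z_q$-translates. We also require that $\bar Q_i\subset B'$ or $\bar Q_i\cap\bar B=\emptyset$, and list the charts contained in $B'$ first.

Let $C_i$ be the compact union of the orbits meeting $\{0\}\times\frac12\bar D_i$. By compactness we can arrange that the sets $C_i$ cover $M\setminus B$. After shifting the charts slightly along the flow, the center $p_j$ of $Q_j$ lies on no $\Z_q$-translate of $\{0\}\times\bar D_i$ for $i\neq j$.

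Join one point of $W$ to all the points $p_i$ by smooth arcs in $M\setminus\Fix S$. The $\Z_q$-orbit of these arcs has an invariant neighborhood $O\subset M\setminus\Fix S$ such that $O/\Z_q$ is connected and, since $s>1$, $\CH^s(O)<\eps/2$. Compactly supported Hamiltonian diffeomorphisms of $O/\Z_q$ act transitively on $l$-tuples of distinct points. Hence there is an equivariant $g_0$, supported in $O$, such that $W_0=g_0(W)$ contains all $p_i$.

We now construct equivariant maps $g_i$, supported in $\Z_qQ_i$, such that $W_i=g_i(W_{i-1})$ meets every orbit in $C_1\cup\dots\cup C_i$ and contains $p_j$ for $j>i$. By compactness, the orbits in $C_1\cup\dots\cup C_{i-1}$ spend a fraction of time at least $\sigma>0$ in $W_{i-1}$. Put $Q=(-\tau,\tau)\times D_i$. Any orbit spends a fraction at most $q\tau/\tau_i$ of its time in $\Z_qQ$. Take $\tau$ so small that this is less than $\sigma$ and that $p_j\notin\Z_qQ$ for $j>i$. Then a map supported in $\Z_qQ$ preserves what has already been achieved. It remains to find a Hamiltonian diffeomorphism, compactly supported in $Q$, such that the image of $W_{i-1}\cap Q$ meets every segment $(-\tau,\tau)\times\{w\}$, $w\in\frac12\bar D_i$.

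For small $r$, take a maximal $r/2$-separated subset of $\frac12\bar D_i$. Color it, with a number of colors depending only on $n$, so that points of the same color are $10r$ apart. Lift the points of the $c$th color to the level $t=10cr$. This gives $O(r^{1-2n})$ target points in $Q$, pairwise at least $10r$ apart, whose $r$-balls meet all the segments.

The open set $W_{i-1}\cap Q$ contains $p_i$, and hence a fixed ball away from $t=0$. Half of that ball contains at least $\mathit{const}\cdot r^{-2n}$ points which are $10r$ apart. For small $r$ we can therefore select in it as many source points as there are targets. Translate the closed $r$-balls about the sources to the targets, one at a time, keeping the moving center more than $3r$ away from the other centers and from $\p Q$. This is possible because the excluded closed balls are disjoint and far from $\p Q$, so the allowed region is connected. Each motion is generated by linear Hamiltonians cut off near the moving ball. Extending the result equivariantly gives $g_i$.

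Set $g=g_l\circ\dots\circ g_0$. By the ordering of the charts, $g^{-1}(B)\subset g_0^{-1}(B')\subset B'\cup O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim-one}]
Let $W_1,W_2,\dots$ run through a countable basis of non-empty open sets, each occurring infinitely often. We construct maps $\varphi_j=\Psi_jS_{a_j}\Psi_j^{-1}$, where $a_j$ has prime denominator $q_j>n$, starting with $\Psi_1=\id$.

Apply Lemma \ref{lemma:AK} with $q=q_j$, $W=\Psi_j^{-1}(W_j)$ and $s=1+1/j$. Put $\Psi_{j+1}=\Psi_jg^{-1}$ and $X_j=\Psi_{j+1}(B)$. Since $\Psi_j$ is Lipschitz, $\CH^{1+1/j}(X_j)<1/j$ when $\eps$ is small. We have $\Psi_{j+1}S_{a_j}\Psi_{j+1}^{-1}=\varphi_j$. Hence, for $a_{j+1}$ close to $a_j$ and $q_{j+1}$ large, $\varphi_{j+1}$ is as $C^\infty$-close to $\varphi_j$ as we wish and has the following properties:
\begin{itemize}
\item every point of $M\setminus X_j$ enters $W_j$ within $q_{j+1}$ iterations;
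\item no point at distance at least $1/j$ from $\Fix S$ has period at most $j$.
\end{itemize}
Both conditions are open. If the convergence is fast enough, the maps $\varphi_j$ converge in $C^\infty$ to a Hamiltonian diffeomorphism $\varphi$ satisfying them for all $j$.

The periodic points of $\varphi$ are exactly the $n+1$ points of $\Fix S$. The set of points whose forward orbits miss a basis set $W$ lies in $X_j$ whenever $W_j=W$. It therefore has zero $\CH^s$ for every $s>1$. Taking the union over $W$ gives the upper bound on the dimension, and Theorem \ref{thm:continua} gives the lower bound.
\end{proof}

\subsection{An isolated invariant torus}
We now prove Theorem \ref{thm:example}. We deform the invariant tori of a rotation so that all of them but one keep the same linear dynamics. On the remaining torus the flow in the first $d$ angles has a stopping point, as in the Stepanoff flows, \cite{Ox}. The other tori are linearized by solving a cohomological equation, as in Kolmogorov's classical treatment of time changes.

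\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $(\theta,I)\in\T^n\times\R^n$, with $|I|$ small, be action-angle coordinates near a regular orbit of the standard torus action. The function $H_0=\alpha\cdot I$ extends to a Hamiltonian generating a rotation of $M$.

Write $\bth=(\theta_1,\dots,\theta_d)\in[-\frac12,\frac12]^d$ and $a=(\alpha_1,\dots,\alpha_d)$. Take for $a$ a transcendental multiple of a basis of a real number field of degree $d$, and complete it to $\alpha$ so that $1,\alpha_1,\dots,\alpha_n$ are independent over $\Q$. Then $\varphi_{H_0}$ has exactly $n+1$ periodic points, and $|j\cdot a|\geq c|j|^{1-d}$ for $j\in\Z^d\setminus\{0\}$. The numbers $j\cdot a$ with $|j|\leq R$ are thus $c(2R)^{1-d}$-separated, whence
\begin{equation}
\label{eq:divisors}
\sum_{0<|j|\leq R}|j\cdot a|^{-1}\leq CR^{d-1}\log 2R .
\end{equation}
Fix the exponents
$$
m=d-\tfrac12,\qquad \nu=1+\tfrac1{4d},\qquad A=m+\nu .
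$$
Then $A>\nu d$, and $8dA$ is an even integer.

\emph{Step 1: a family of time changes.} Since $m<d$, there is a smooth radial non-increasing function $\chi$ on $\R^d$ which equals $|\xi|^{-m}$ for $|\xi|\geq1$ and has the same integral over the unit ball as $|\xi|^{-m}$. The function $b=m\chi+\xi\cdot\nabla\chi$ is supported in the unit ball and satisfies $b\leq m\chi$. It has zero integral by the divergence theorem.

Let $\kappa\colon(0,\infty)\to[0,\kappa_0]$ be smooth, equal to $\kappa_0>0$ on $(0,\frac14]$ and to $0$ on $[\frac13,\infty)$. For $r>0$, define a smooth function of mean one on $\T^d$ by
$$
\rho_r(\bth)=1+\int_r^\infty\kappa(s)\,s^{-m-1}\,b(\bth/s)\,ds .
$$
We have $s^{-m-1}b(\bth/s)=-\p_s\big(s^{-m}\chi(\bth/s)\big)$. Hence, for small $\kappa_0$,
\begin{equation}
\label{eq:rho}
\rho_r=\kappa_0r^{-m}\chi(\bth/r)+\beta_r(\bth),\qquad \tfrac12\leq\beta_r\leq\tfrac32,
\end{equation}
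where $\beta_r=\beta$ is smooth and independent of $r$ for $r\leq\frac14$. Moreover,
\begin{equation}
\label{eq:drho}
r\p_r\rho_r=-\kappa(r)\,r^{-m}b(\bth/r)\geq-m\rho_r .
\end{equation}
For $r\leq|\bth|$, the value $\rho_r(\bth)=\rho_0(\bth):=\kappa_0|\bth|^{-m}+\beta(\bth)$ does not depend on $r$.

Let $\psi_r$ be the solution of $a\cdot\nabla\psi_r=\rho_r-1$ with zero mean. It vanishes for $r\geq\frac13$. We claim that for $r\leq\frac13$, $i\geq0$ and $l\geq1$,
\begin{equation}
\label{eq:psi}
\big|(r\p_r)^i\,\p_\theta^l\psi_r\big|\leq C_{il}\,r^{1-m-l}\log(1/r).
\end{equation}
Indeed, $\psi_r=\int_r^\infty\kappa(s)s^{-m-1}w_s\,ds$, where $a\cdot\nabla w_s=b(\bth/s)$. The Fourier coefficients of $b(\bth/s)$ are $s^d\hat b(sj)$, with $\hat b$ rapidly decreasing. Summing over dyadic ranges of $|j|$ with the help of \eqref{eq:divisors} gives $|\p_\theta^lw_s|\leq Cs^{1-l}\log(1/s)$. Applying $s\p_s$ replaces $b$ by $-\xi\cdot\nabla b$, for which the same bound holds. Integration in $s$ proves \eqref{eq:psi}.

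\emph{Step 2: the invariant tori.} On the space of parameters $P\in\R^n$ we use the linear coordinates $h=\alpha_1P_1+\dots+\alpha_dP_d$ and $P'=(P_2,\dots,P_n)$. The corresponding coordinates of $I$ are denoted by $(y,I')$. Fix $\eps>0$ such that $\{|y|,|I'|\leq\eps\}$ lies in the chart. For $0<\eta\leq\eps$, set
$$
r(P)=\Big((h/\eta)^{8d}+\big(|P'|/\eps\big)^{8dA}\Big)^{1/(8dA)} .
$$
This function is smooth for $P\neq0$ and satisfies
$$
r(s^Ah,sP')=s\,r(P),\quad |h|\leq\eta r^A,\quad 0\leq h\,\p_hr\leq r/A,\quad |\p_{P'}r|\leq1/\eps .
$$
For $P\neq0$, put $\Sigma(\theta,P)=P\cdot\theta+h\,\psi_{r(P)}(\bth)$ and $I=\p_\theta\Sigma$. Explicitly,
\begin{equation}
\label{eq:map}
y=h\,\rho_r(\bth),\qquad I'=P'+h\,\p'\psi_r(\bth),
\end{equation}
where $r=r(P)$ and $\p'=(\p_{\theta_2},\dots,\p_{\theta_n})$. By \eqref{eq:rho} and \eqref{eq:psi}, this extends continuously by $I=0$ at $P=0$. Also, $I=P$ where $r\geq\frac13$.

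We claim that, for small $\eta$, the map $(\theta,P)\mapsto(\theta,I)$ is a homeomorphism of $\T^n\times\R^n$ and a diffeomorphism on $\{P\neq0\}$. By \eqref{eq:drho},
\begin{equation}
\label{eq:monotone}
\p_hy\geq(1-m/A)\,\rho_r\geq(1-m/A)/2 .
\end{equation}
Thus $h\mapsto y$ is a homeomorphism of $\R$ for fixed $\theta$ and $P'$. For $r\leq\frac13$ we have, with constants independent of $\eta$,
$$
\p_{P'}y=O(\eta r^{\nu-1}),\quad
\p_hI'=O\big(r^{-m}\log\tfrac1r\big),\quad
\p_{P'}I'=\id+O\big(\eta r^{\nu-1}\log\tfrac1r\big).
$$
Furthermore, $\p_{P'}y=0$ unless $|\bth|\leq r$, and in that case $\rho_r\geq\kappa_0r^{-m}$. Therefore the derivative of $I'$ in $P'$ at fixed $\theta$ and $y$ is
$$
\p_{P'}I'-\frac{\p_hI'\otimes\p_{P'}y}{\p_hy}=\id+O\big(\eta r^{\nu-1}\log\tfrac1r\big)=\id+O(\eta).
$$
Fix $\eta$ small. Then, for fixed $\theta$ and $y$, the map $P'\mapsto I'$ is the identity plus a contraction, and so is bijective. This proves the claim.

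Define
$$
H(\theta,I)=\alpha\cdot P(\theta,I)=h(\theta,I)+\sum_{i>d}\alpha_iI_i ,\qquad K=\{\bth=0,\ I=0\}.
$$
Outside a compact part of the chart $H=H_0$, so $H$ extends to $M$.

\emph{Step 3: regularity.} On the open set $\{r(P)<|\bth|\}$, which contains $\{I=0\}\setminus K$, we have
\begin{equation}
\label{eq:outer}
h=y/\rho_0(\bth).
\end{equation}
Hence $H$ is smooth outside $K$. The quantity $s=\max(|\bth|,r(P))$ tends to zero as $(\theta,I)$ approaches $K$. We show that near $K$ the derivatives of $h$ of order $l$ in $(\theta,I)$ satisfy
\begin{equation}
\label{eq:reg}
|\p^lh|\leq C_l\,s^{A-\nu l}.
\end{equation}

If $r<|\bth|=s$, this follows from \eqref{eq:outer}, since $y=h\rho_0=O(s^\nu)$ and $\p^l(1/\rho_0)=O(s^{m-l})$.

If $|\bth|\leq r=s$, treat $s$ as a constant and rescale:
$$
\bth=s\tilde\theta,\quad h=s^A\tilde h,\quad P'=s\tilde P',\quad y=s^\nu\tilde y,\quad I'=s\tilde I' .
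$$
With $\tilde r=r(\tilde h,\tilde P')$, the map \eqref{eq:map} becomes
$$
\tilde y=\kappa_0\,\tilde h\,\tilde r^{-m}\chi(\tilde\theta/\tilde r)+O(s^m),\qquad
\tilde I'=\tilde P'+O\big(s^{\nu-1}\log\tfrac1s\big).
$$
By \eqref{eq:rho} and \eqref{eq:psi}, the error bounds hold with all derivatives on the compact set $\{|\tilde\theta|\leq2,\ \frac12\leq\tilde r\leq2\}$. By \eqref{eq:monotone}, the Jacobian there is bounded away from zero for small $s$. So the derivatives of the inverse map at our point are bounded uniformly in $s$. On returning to the original variables, each differentiation costs at most a factor $s^{-\nu}$. This proves \eqref{eq:reg}.

Since $A>\nu d$, all derivatives of $h$ of order at most $d$ tend to zero at $K$. Thus $H$ is of class $C^d$.

\emph{Step 4: dynamics.} For $P\neq0$ we have $H(\theta,\p_\theta\Sigma)=\alpha\cdot P$. The graph of $\p_\theta\Sigma(\cdot,P)$ is a Lagrangian torus in a level set of $H$, and is therefore invariant. Differentiating the identity in $P$ shows that $\Theta=\p_P\Sigma$ satisfies $\dot\Theta=\alpha$ on this torus. By Step 2, $\theta\mapsto\Theta$ is a local diffeomorphism of $\T^n$. It is homotopic to the identity, and hence a diffeomorphism. So $\varphi_H$ is conjugate on this torus to the minimal translation by $\alpha$.

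On $K$ we have $dh=0$, and $\varphi_H$ is the translation by $(\alpha_{d+1},\dots,\alpha_n)$. On $\{I=0\}\setminus K$, by \eqref{eq:outer}, $I$ stays zero and $\bth$ moves with velocity $a/\rho_0(\bth)$. An irrational line passes through $0\in\T^d$ at most once. Hence such an orbit is not closed, and its projection to $\T^d$ contains a dense half-line.

It follows that the periodic points outside $K$ are those of $\varphi_{H_0}$. It also follows that every flow line in the chart which is not in $K$ leaves $\{|\bth|<\frac14\}$. An orbit of $\varphi_H$ staying close enough to $K$ would give a flow line staying in this set. Hence $K$ is isolated.
\end{proof}

\begin{Remark}
\label{rmk:smooth}
The smoothness of $H$ is limited by the condition $m<d$, which makes $\rho_0$ integrable and allows all the nearby tori to have the same frequency. The construction therefore gives no $C^\infty$ example in a fixed dimension.
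\end{Remark}

\section{Low-energy cylinders and the proofs of Theorems \ref{thm:sweep} and \ref{thm:main}(ii)}
\label{sec:energy}

That Floer cylinders of small energy shadow orbits, uniformly in the period, is the principle behind \cite{Br}, the crossing energy theorem \cite[Thm.\ 6.1]{GG}, and the connected families of invariant sets in \cite{CP}. Here we use it to lift the cap product to the space of pseudo-orbits. We also need a version which tolerates an arbitrary perturbation near $K$.

\subsection{Low-energy cylinders}
Given a closed set $K$, call a $\delta$-pseudo-orbit $z_0,\dots,z_k$ \emph{closed modulo $K$} if either $\dist(z_0,z_k)<\delta$, or both $z_0$ and $z_k$ are within $\delta$ of $K$.

\begin{Lemma}
\label{lemma:energy}
For every $\delta>0$ there is $\eps\in(0,\lambda/2)$, depending only on $\delta$ and $H$, such that the following holds for all $k\in\N$, all $s\in\R$ and all Floer cylinders $u$ for $F$ with $E(u)<\eps$.
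\begin{itemize}
\item[(a)] If $F$ is sufficiently $C^2$-close to $H^{\nat k}$, then $\big(u(s,j)\big)_{j\in\Z/k\Z}\in Z_k(\delta)$.
\item[(b)] Let $G$ be any Hamiltonian supported in $(\frac13,\frac23)\times U$, where $U$ lies within $\delta/2$ of $K$. If $F$ is sufficiently $C^2$-close to $H^{\nat k}\nat G$, then $u(s,0),\dots,u(s,k)$ is a $\delta$-pseudo-orbit closed modulo $K$.
\end{itemize}
\end{Lemma}

\begin{proof}
We use a standard local estimate. Given $\delta'>0$ and a bound on the $C^2$-norm of the Hamiltonian, a solution of the Floer equation on a disk of radius $1/4$ with sufficiently small energy has $|\p_su|<\delta'$ at the center. Indeed, consider a sequence of solutions with energies tending to zero. Their gradients are locally bounded, since otherwise rescaling would produce a non-constant holomorphic plane of zero energy. Elliptic estimates give local $W^{2,p}$ bounds for all $p<\infty$, so a subsequence converges in $C^1$ near the center. The limit has $\p_su=0$.

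Take $\delta'$ much smaller than $\delta$, and $\eps<\delta'^2$ small enough for this estimate. In both (a) and (b), the $C^2$-norm of $F$ for $t\in[-\frac14,k+\frac14]$ is bounded in terms of $H$ alone. Hence $|\p_su|<\delta'$ on $\R\times[0,k]$, and $|\p_tu-X_H(u)|=O(\delta')$ there. Gronwall's inequality on each interval $[j,j+1]$ gives (a) and the pseudo-orbit property in (b).

To finish (b), pick $s'$ with $|s-s'|\leq1$ and $\int_k^{k+1}|\p_su(s',t)|^2\,dt<\delta'^2$. For $t\in[k,k+1]$ we may assume that $|X_F|<\delta'$ outside $U$. Then the part of the path $u(s',\cdot)|_{[k,k+1]}$ lying outside $U$ has length $O(\delta')$. So its end points $u(s',k)$ and $u(s',0)$ are either $O(\delta')$-close to each other or both $O(\delta')$-close to $U$. Replacing $s'$ by $s$ moves each end point by at most $\delta'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sweep}}
Take $\eps$ from Lemma \ref{lemma:energy}, and $k$ from Lemma \ref{lemma:dirichlet} with $\eta=\eps/4$. Let $I=(-\eps/2,\eps/2)$, and let $F$ be a smooth non-degenerate Hamiltonian close to $H^{\nat k}$. For some $l$, both $\s_l(F)$ and $\s_{l+n}(F)$ lie in $I$.

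First, $\Phi_{[\pt]}\neq0$ on $\HF^I(F)$. Indeed, let $\sigma$ be a cycle of action $\s_{l+n}(F)$ representing $\alpha_{l+n}$, and let $p\in M$ be generic. If $\Phi_p\sigma$ were a boundary in $\CF^I(F)$, then $\alpha_l$ would have a representative with action below $I$.

By Lemma \ref{lemma:energy}(a), every generator of $\CF^I(F)$ determines a point of $Z_k(\delta)$. Every cylinder between two generators determines a path in $Z_k(\delta)$ joining their points. Consequently,
$$
\CF^I(F)=\bigoplus_ZC_Z ,
$$
where $Z$ ranges over the components of $Z_k(\delta)$, and the differential and all the maps $\Phi_\zeta$ preserve the summands. Choose $Z$ such that $\Phi_{[\pt]}\neq0$ on $\HH(C_Z)$.

Suppose that $e_0^*\mu=0$ in $\HH^{2n}(Z)$. The space $Z$ is an oriented manifold, and the closed submanifold $e_0^{-1}(p)\subset Z$ is Poincar\'e dual to $e_0^*\mu$. Hence it bounds a locally finite smooth chain $\Gamma$ in $Z$. On the moduli spaces of parametrized cylinders between generators of $C_Z$, consider the evaluation map
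$$
\operatorname{ev}(u)=\big(u(0,j)\big)_{j\in\Z/k\Z}\in Z .
$$
The energies are less than $\lambda$, so these spaces are compact up to breaking, and $\operatorname{ev}$ maps their compactifications into $Z$. Put $\Gamma$ in general position and let $T\colon C_Z\to C_Z$ count the rigid cylinders with $\operatorname{ev}(u)\in\Gamma$. The ends of the one-dimensional spaces of such cylinders are the broken cylinders and the cylinders with $u(0,0)=p$. Thus $\Phi_p=\pm\p T\pm T\p$ on $C_Z$, contrary to the choice of $Z$. This proves the first assertion.

Now let $H$ be smooth. By \eqref{eq:cap}, $\HH(C_Z)$ is non-zero in $n+1$ different degrees. On the other hand, $C_Z$ is generated by the orbits into which the $k$-periodic orbits of $H$ lying in $Z$ split, each with exactly one capping. The spectral sequence of the action filtration, \cite[Lemma 2.2]{GG}, applied to this summand gives
$$
n+1\leq\dim\HH(C_Z)\leq\sum_y\dim\HF(y),
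$$
where the sum is over the fixed points $y$ of $\varphi^k$ with $(\varphi^j(y))_j\in Z$. By Theorem \ref{thm:HZ}, all other fixed points of $\varphi^k$ have zero local Floer homology. Hence $Z$ contains the constant sequence at every essential fixed point. \qed

\begin{Remark}
The proof of the first assertion needs only an interval of length $\eps$ containing $\s_l$ and $\s_{l+n}$. Thus Theorem \ref{thm:main}(i) holds whenever $\inf_{k\geq1}\gamma(\varphi^k)=0$. Equivalently, for any Hamiltonian diffeomorphism of $\CP^n$, one proper isolated invariant set with non-zero cohomological Conley index keeps $\gamma(\varphi^k)$ away from zero. In \cite[Thm.\ 3.1]{CGG} this conclusion is obtained, on more general manifolds, from the presence of more than $\dim\HH_*(M)$ hyperbolic periodic points.
\end{Remark}

\subsection{Proof of Theorem \ref{thm:main}(ii)}
\label{sec:capacity}
As in the closing lemmas of \cite{CS,CST}, we perturb $\varphi$ and watch the spectral invariants. If $\chom(K)>0$, a perturbation supported arbitrarily close to $K$ changes the $\gamma$-norm by a definite amount. If $K$ is isolated, the new periodic orbits cannot be responsible for this change.

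\emph{Step 1: the perturbation.} Assume that $\chom(K)>0$. Fix an isolating neighborhood $N\neq M$ of $K$ and an open set $V\supset K$ with $\bar V\subset\Int N$. A $\delta$-pseudo-orbit in $N$ which is closed modulo $K$ yields a bi-infinite $O(\delta)$-pseudo-orbit in $N$: either repeat $z_0,\dots,z_{k-1}$ periodically, or attach half-orbits in $K$ at both ends. By Lemma \ref{lemma:chains}, we can fix $\delta$ such that
\begin{equation}
\label{eq:clopen}
\text{every $\delta$-pseudo-orbit in $N$ which is closed modulo $K$ lies in $\Int N$.}
\end{equation}

Take $\eps$ from Lemma \ref{lemma:energy}, and $\eta>0$ with $10\eta<\min\big(\chom(K),\eps/8\big)$. Take $k$ from Lemma \ref{lemma:dirichlet}. Choose an open set $U\supset K$, within $\delta/2$ of $K$, such that $\varphi^{-j}(\bar U)\subset V$ for $0\leq j\leq k$.

Some Hamiltonian $G$ supported in $U$ has $\gamma(\varphi_G)>10\eta$. After stopping its flow earlier and changing time, $\gamma(\varphi_G)=10\eta$ and $G$ is supported in $(\frac13,\frac23)\times U$. Let $F$ be a smooth non-degenerate Hamiltonian very close to $H^{\nat k}\nat G$. By the triangle inequality,
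\begin{equation}
\label{eq:gammaF}
7\eta<\gamma(\varphi_F)<13\eta<\eps/4 .
\end{equation}
By \eqref{eq:gamma}, $\gamma(\varphi_F)=c_+-c_-$, where $c_-=\s_l(F)$ and $c_+=\s_{l+n}(F)$ for some $l$. Set $I=[c_--\eps/2,\,c_-+\eps/2)$.

\emph{Step 2: splitting the complex.} Write $\CF^I(F)=C_K\oplus C'$, where $C_K$ is generated by the orbits $y$ with $y(j)\in N$ for all $0\leq j\leq k$, and $C'$ by the remaining orbits. Let $u$ be a cylinder between generators of $\CF^I(F)$. By Lemma \ref{lemma:energy}(b) and \eqref{eq:clopen}, the set of $s\in[-\infty,\infty]$ such that $u(s,j)\in N$ for all $j$ is both open and closed. Therefore $C_K$ and $C'$ are subcomplexes. For the same reason, if $p\notin N$ is generic, then $\Phi_p$ on $\CF^I(F)$ vanishes on $C_K$ and takes values in $C'$.

A periodic orbit $y$ of $H^{\nat k}\nat G$ with $y(k)\in\bar U$ has $y(j)\in V$ for $0\leq j\leq k$. Any other is a periodic orbit of $H^{\nat k}$, with the same action. The periodic orbits of $F$ are close to these. Hence all generators of $C'$ have action in $\lambda\Z+(-\eta,\eta)$. Since $I$ has length less than $\lambda/2$, their actions differ from each other by less than $2\eta$.

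\emph{Step 3: locating $c_-$ and $c_+$.} Let $\sigma$ be a cycle of action $c_+$ representing $\alpha_{l+n}$, and let $\sigma'$ be its component in $C'$. In $\CF^I(F)$ we have $\Phi_p\sigma=\Phi_p\sigma'\in C'$. This cycle is non-zero in $\HF^I(F)$, because $c_-\in I$.

Let $\zeta$ be a cycle of action $c_-$ representing $\alpha_l$. By \eqref{eq:depth} and \eqref{eq:gammaF}, the boundary $\zeta-\Phi_p\sigma$ has a primitive of action less than $c_-+\eps/2$. So $\zeta$ and $\Phi_p\sigma$ are homologous in $\CF^I(F)$, and $\zeta$ has a non-zero component in $C'$. Thus some generator of $C'$ has action at most $c_-$.

Next, $\sigma'$ is a cycle in $\CF^I(F)$, so its boundary in the total complex has action below $I$. By \eqref{eq:depth}, $\p\sigma'=\p w$ for a chain $w$ of action less than $c_-$. The cycle $\Phi_p\sigma-\Phi_p(\sigma'-w)$ has action less than $c_-$, so it does not represent $\alpha_l$. Hence the cycle $\sigma'-w$ is not a boundary. It has the degree of $\alpha_{l+n}$, and therefore represents a non-zero multiple of $\alpha_{l+n}$. Thus some generator of $C'$ has action at least $c_+$.

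By Step 2, $\gamma(\varphi_F)=c_+-c_-<2\eta$. This contradicts \eqref{eq:gammaF}. \qed

\end{document}
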